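\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\car}{\curvearrowright}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\rL}{\mathrm L}
\newcommand{\Hb}{\mathrm H^2_{\mathrm b}}
\newcommand{\LR}{\mathbf{LR}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\supp}{\operatorname{supp}}

\title[Superrigidity for left-right wreath products]{$OE$ and $W^*$-superrigidity for arbitrary actions by left-right wreath product groups}
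\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the left-right wreath product $(\Z/2\Z)\wr_\G(\G\times\G)$ is superrigid for measure equivalence whenever $\G$ is finitely generated, icc and acylindrically hyperbolic, for instance a free group. All of its free ergodic probability measure preserving actions are OE-superrigid. With an arbitrary lamp group $H$, the measure equivalence class remembers exactly the isomorphism class of $\G$ and the orbit equivalence class of $H$. A variant with partially free lamps turns \emph{every} finitely generated non-amenable icc group into a group all of whose free ergodic actions are virtually W$^*$-superrigid. In particular, each finitely presented group is a retract of a finitely presented group with this property.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and Notations}

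This paper asks how much of a wreath product group, and of its action, can be recovered from the orbit equivalence relation or the II$_1$ factor of an \emph{arbitrary} free ergodic probability measure preserving (p.m.p.) action. For several families of wreath products of left-right type we show that, up to finite groups, everything can.

Two free ergodic p.m.p.\ actions $G\car X$ and $\Theta\car Y$ are \emph{orbit equivalent} (OE) if some isomorphism $X\simeq Y$ matches their orbits, and \emph{stably OE} if this holds after restricting to non-null subsets. Groups admitting OE, respectively stably OE, actions are called orbit equivalent, respectively \emph{measure equivalent} (ME). By \cite{Si55}, an orbit equivalence is the same as an isomorphism $\rL^\infty(X)\rtimes G\simeq \rL^\infty(Y)\rtimes\Theta$ that matches the Cartan subalgebras. One speaks of \emph{superrigidity} when such an equivalence, with no hypothesis on the second group or action, forces it to be essentially the first. At the opposite extreme, all infinite amenable groups are orbit equivalent \cite{OW80}.

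Wreath products have been a main source of rigidity since Popa's work on Bernoulli actions \cite{Po06b,Po08}. They provided the first groups determined by their von Neumann algebras \cite{IPV13}. Berbec and Vaes \cite{BV14} then showed that the left-right wreath product $(\Z/2\Z)\wr_\G(\G\times\G)$ has this property for many groups $\G$, including the icc hyperbolic ones. Drimbe and Vaes \cite[Theorem 5.1]{DV23} proved an OE-superrigidity theorem for the wreath product actions of left-right wreath products. These results concern the group factor, or actions of Bernoulli type.

According to \cite{CPS12}, Popa suggested in 2007 that every action of a wreath product should show some rigidity. Sako \cite{Sa09}, and then Chifan, Popa and Sizemore \cite{CPS12}, confirmed this for certain classes: if $H\wr\G$ and $K\wr\La$ both belong to the class and are ME, then $\G$ and $\La$ are ME. When all four groups are icc with property (T), it is shown in \cite{CPS12} that the cores $H^{(\G)}$ and $K^{(\La)}$ are ME as well. That paper asks how far these two phenomena extend, and it also obtains a W$^*$-rigidity theorem under a compactness assumption on the action. For plain wreath products there are limits to what can be expected. Orbit equivalent acting groups give orbit equivalent wreath products \cite{DKLT22}, and Tucker-Drob and Wr\'obel \cite{TW24} proved that $(\Z/2\Z)\wr\F_2$ is orbit equivalent to $\Z\wr\F_2$.

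Superrigidity for all actions of a group has been proved in quite different settings. Following Furman's work on higher rank lattices \cite{Fu99a,Fu99b}, ME-superrigidity was established for mapping class groups \cite{Ki10}, certain amalgams of rigid groups \cite{Ki11}, $\mathrm{Out}(\F_n)$ \cite{GH21} and generalized Higman groups \cite{HH22}, among others. Groups all of whose actions are W$^*$-superrigid were found in \cite{HPV13,CIK15,CK15,HH22}. The proofs rest on the geometry of the particular groups. We show that both properties can be obtained from a left-right construction whose input may be as flexible as a free group.

Let $\G$ be a finitely generated icc group, let $r\in\{2,3\}$, and put $L=\G^r=\G_1\times\dots\times\G_r$. For $a<b$ let $I_{ab}$ be a copy of $\G$, on which $L$ acts by $\ell\cdot\gamma=\ell_a\gamma\ell_b^{-1}$, and let $I$ be the disjoint union of the sets $I_{ab}$. For $k=1,2,3$, the class $\LR(k)$ consists of the groups $G=N\rtimes L$ described in item $(k)$:

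\begin{enumerate}
\item $r=2$, $\G$ is acylindrically hyperbolic, and $N=H^{(I)}$ for a nontrivial countable group $H$. Thus $G=H\wr_\G(\G\times\G)$.
\item $r=3$, $\G$ has property (T), and $N=(\Z/2\Z)^{(I)}$. Thus $G=(\Z/2\Z)\wr_I\G^3$.
\item $r=3$, $\G$ is \emph{any} non-amenable group, and $N=N_{12}\times N_{13}\times N_{23}$, where $N_{ab}$ is the free product of copies of $\Z/2\Z$ indexed by $I_{ab}$.
\end{enumerate}
In the last case we write $G=T(\G)$. This group has the presentation
\begin{equation}\label{pres}
T(\G)=\big\langle\, \G^3,\ s_{12},s_{13},s_{23}\ \big|\ s_{ab}^2,\ [s_{ab},s_{a'b'}],\ [s_{ab},\ell]\text{ for }\ell_a=\ell_b\,\big\rangle,
\end{equation}
since $L$ is transitive on the product of any two distinct orbits in $I$.

Two groups are \emph{virtually isomorphic} if they become isomorphic after passing to finite index subgroups and dividing by finite normal subgroups. Two ergodic actions are \emph{virtually conjugate} if they are induced from actions of finite index subgroups that become conjugate after dividing the groups and the spaces by finite normal subgroups. An action is \emph{aperiodic} if every finite index subgroup acts ergodically.

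\begin{thm}\label{A}
Let $G\in\LR(k)$ for some $k=1,2,3$, with $H=\Z/2\Z$ if $k=1$. Then every countable group measure equivalent to $G$ is virtually isomorphic to $G$.

Moreover, let $G\car X$ and $\Theta\car Y$ be free ergodic p.m.p.\ actions, with $\Theta$ an arbitrary countable group. If they are stably OE, then they are virtually conjugate. If they are OE and $G\car X$ is aperiodic, then they are conjugate.
\end{thm}

For instance, $(\Z/2\Z)\wr_{\F_2}(\F_2\times\F_2)$ is ME-superrigid, although it is an extension of a product of free groups by an infinite abelian group. The class $\LR(2)$ contains ME-superrigid torsion groups (Remark \ref{examples}).

For arbitrary lamps we obtain a complete classification. It gives both phenomena of \cite{CPS12} in the left-right setting, in a sharper form and with no assumption on the second group.

\begin{thm}\label{B}
Let $\G,\La$ be finitely generated, icc, acylindrically hyperbolic groups and let $H,K$ be nontrivial countable groups.
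\begin{enumerate}
\item $H\wr_\G(\G\times\G)$ and $K\wr_\La(\La\times\La)$ are measure equivalent if and only if $\G\simeq\La$ and $H$ is orbit equivalent to $K$.
\item Any countable group $\Theta$ measure equivalent to $H\wr_\G(\G\times\G)$ has a normal subgroup $\Theta_1$ measure equivalent to $H^{(\G)}$ such that $\Theta/\Theta_1$ is commensurable with $\G\times\G$.
\end{enumerate}
\end{thm}

With commuting lamps the crossed product can have several Cartan subalgebras (Remark \ref{twocartan}). In the third class this cannot happen, and superrigidity passes to the von Neumann algebra.

\begin{thm}\label{C}
Let $\G$ be any finitely generated non-amenable icc group and let $T(\G)\car X$ be any free ergodic p.m.p.\ action. Suppose that
\[
\rL^\infty(X)\rtimes T(\G)\simeq(\rL^\infty(Y)\rtimes\Theta)^t
\]
for some $t>0$ and some free ergodic p.m.p.\ action $\Theta\car Y$ of a countable group. Then the two actions are virtually conjugate. If $t=1$ and $T(\G)\car X$ is aperiodic, then they are conjugate.
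\end{thm}

\begin{cor}\label{D}
Every finitely generated (respectively, finitely presented) group is a retract of a finitely generated (respectively, finitely presented) group satisfying the conclusions of Theorems \ref{A} and \ref{C}.
\end{cor}

The proofs start from a coupling of two groups $N\rtimes\G^r$ and $N'\rtimes\La^r$ in the same class. Bounded cohomology, used in the manner of Monod and Shalom \cite{MS06}, and a combinatorial form of Popa's spectral gap argument \cite{Po08} show that the coupling matches the acting groups. It then matches the individual lamps, which produces a random bijection $\phi\colon\G\to\La$. The main new point is that $\phi$ must be affine. Its defect $\phi(1)\phi(u)^{-1}\phi(uv)\phi(v)^{-1}$ is bounded in probability, because the coupling respects the left and the right translations separately. The defect is also equivariant under conjugation, because the coupling respects the diagonal subgroup. The icc condition then forces it to be trivial. This step is a measured counterpart of the observation of Fujiwara and Kapovich \cite{FK16} that the defects of a quasihomomorphism have finite conjugacy classes under its image. We conclude with Furman's method \cite{Fu99a} and, for Theorem \ref{C}, with Ioana's theorem on amalgamated free products \cite{Io15}.

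\medskip
\noindent{\bf Organization of the paper.} Section \ref{s:walls} describes the groups and a system of walls on which they act. Section \ref{s:inter} contains intertwining lemmas for couplings. In Sections \ref{s:normal} and \ref{s:comm} we locate the normal subgroups and the acting group, and in Section \ref{s:law} we recover the multiplication of $\G$. The main theorems are proved in Sections \ref{s:OE} and \ref{s:W}.

\medskip
\noindent{\bf Notations.} Groups are countable, icc groups are infinite, maps are measurable, and null sets are ignored.

A \emph{coupling} of $G$ and $G'$ is a nonzero standard $\sigma$-finite measure space $(\Om,m)$ with commuting measure preserving actions of $G$ on the left and of $G'$ on the right, each having a fundamental domain of finite measure. Two groups are ME exactly when they have a coupling \cite{Fu99b}. To \emph{shrink} $\Om$ is to replace it by a non-null $G\times G'$-invariant subset, which is again a coupling.

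We let $X$ be a fundamental domain for $G'$, with normalized measure $\mu$. The formula
\[
gx=(g\cdot x)\,\om(g,x)
\]
defines a p.m.p.\ action $G\car X$ and a cocycle $\om\colon G\times X\to G'$. If $S$ is a countable $G'$-set, then $G$ acts on $X\times S$ by $g(x,s)=(g\cdot x,\om(g,x)s)$. For $P<G$, a family $(A_x)_{x\in X}$ of subsets of $S$, or of measures on $S$, is \emph{$P$-equivariant} if $A_{g\cdot x}=\om(g,x)A_x$ for all $g\in P$. Setting $A_{xg'}=g'^{-1}A_x$ identifies such families with the maps on $\Om$ that are $P$-invariant and $G'$-equivariant. All of this also applies with the roles of $G$ and $G'$ exchanged.

A \emph{Markov operator} is a positive, integral preserving linear map between $\rL^1$-spaces. It is a contraction.

\section{Left-right wreath products and their walls}\label{s:walls}

Let $G=N\rtimes L$ belong to one of the three classes. We write $H$ for the lamp group, which is $\Z/2\Z$ when $k=2,3$. The copies of $H$ and of $h\in H$ at a site $i\in I$ are $H_i$ and $h_i$, and $s_i$ is the generator of $H_i$ when $|H|=2$. The \emph{support} of $n\in N$ is the finite set of sites occurring in its reduced form. The stabilizer of $i$ in $L$ is $L_i$, and we put $I_{ba}=I_{ab}$, $N_{ba}=N_{ab}$.

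Since $I_{ab}=L/\{\ell:\ell_a=\ell_b\}$, each permutation of the coordinates of $L$ extends to an automorphism of $G$ that permutes the lamps. We may therefore \emph{renumber} the coordinates. As $\G$ has trivial center, $L$ acts faithfully on $I$. If $r=3$, the kernel of the action on $I_{ab}$ is the remaining factor $\G_c$, so $L$ acts faithfully on the union of any two orbits.

\begin{lem}\label{icc}
\begin{enumerate}
\item The only finite $L_i$-orbit in $I$ is $\{i\}$.
\item Every $n\in N\setminus\{1\}$ has infinitely many $L$-conjugates, and $G$ is icc.
\item If $Q$ is icc, then every nontrivial $\alpha\in\Aut(Q)$ has infinitely many conjugates under $\mathrm{Inn}(Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may take $i=1\in I_{ab}$. Then $L_i$ acts on $I_{ab}$ by conjugation. If $r=3$, then $L_i$ contains $\G_c$, which acts freely on the other two orbits.

(2) The support of $n$ is finite and nonempty, and all $L$-orbits in $I$ are infinite. Elements outside $N$ have infinite conjugacy classes because $L$ is icc.

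(3) Otherwise $\alpha$ is the identity on a finite index normal subgroup $Q_0$. Then $g^{-1}\alpha(g)$ centralizes $Q_0$ for every $g\in Q$, so it is trivial.
\end{proof}

\begin{lem}\label{amalgam}
Let $G\in\LR(3)$ and $\{a,b,c\}=\{1,2,3\}$. Put
\[
P_c=(N_{ac}\times N_{bc})\rtimes\G_c,\qquad G_c=N_{ab}\rtimes(\G_a\times\G_b).
\]
Then $G=P_c\rtimes G_c$, the group $P_c$ commutes with $N_{ab}$, $P_a\cap P_b=N_{ab}$, and $P_1\cap P_2\cap P_3=1$. Moreover
\[
G_c=(\G\times\G)*_\Delta(\Delta\times\Z/2\Z),
\]
where $\Delta$ is the diagonal, and $\Delta\cap w\Delta w^{-1}=1$ for some $w\in G_c$. In particular $G_c$ is acylindrically hyperbolic.
\end{lem}

\begin{proof}
The assertions up to the amalgam decomposition follow from the definitions. Let $i_0,\dots,i_n\in I_{ab}=\G$ be distinct, with $i_0=1$ and the others generating $\G$, and put $w=s_{i_0}\cdots s_{i_n}$. If both $\ell$ and $w\ell w^{-1}$ lie in $\G\times\G$, then $\ell$ commutes with $w$. So $\ell$ fixes $i_0,\dots,i_n$, and $\ell=1$. Finally, a nontrivial amalgam with such an element $w$ is virtually cyclic or acylindrically hyperbolic \cite[Corollary 2.2]{MO15}.
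\end{proof}

Next we let $G$ act on $N=G/L$, with base point $o=1$, and define an invariant set $\mathcal E$ of \emph{walls}. A wall is a partition of $N$ into \emph{sides}, and it carries a label in $I$.
\begin{itemize}
\item If $k=1,2$, each $i\in I$ labels one wall, the partition of $N$ according to the $i$-th coordinate.
\item If $k=3$, the Cayley graph of $N_{ab}$ for the generators $s_i$ is a tree. Each edge $\{n,ns_i\}$ cuts this tree in two, and the pull back of the cut to $N$ is a wall with label $i$.
\end{itemize}
The labelling is equivariant, with $G$ acting on $I$ through $L$. Let $\mathcal E_{ab}$ be the set of walls with label in $I_{ab}$. For $n,n'\in N$, let $\mathcal S(n,n')$ be the finite set of walls separating them, and put $\mathcal S_{ab}=\mathcal S\cap\mathcal E_{ab}$. Then $d=|\mathcal S|$ is a $G$-invariant metric, and
\begin{equation}\label{quad}
\mathcal S(n_1,n_2)\,\triangle\,\mathcal S(n_1',n_2')\subset\mathcal S(n_1,n_1')\cup\mathcal S(n_2,n_2').
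\end{equation}

Let $\mathcal D$ be the set of all sides and let $\iota(n)\in\{0,1\}^{\mathcal D}$ indicate those containing $n$. This embeds $N$ equivariantly in the affine Hilbert space $\iota(o)+\ell^2(\mathcal D)$, with $\|\iota(n)-\iota(n')\|^2=2d(n,n')$. Hence the kernel $e^{-td}$ is positive definite for every $t>0$.

\begin{lem}\label{center}
To every nonempty bounded set $B\subset N$ one can assign, in a Borel and $G$-equivariant way, a finite set $U(B)\subset\mathcal E$ and a nonempty set $C(B)\subset N$ whose points are separated only by walls in $U(B)$. In particular $C(B)$ is finite if $|H|=2$ or $U(B)=\emptyset$.
\end{lem}

\begin{proof}
Let $\zeta$ be the circumcenter of $\iota(B)$, and call a side $D$ \emph{heavy} if $\zeta(D)>1/2$. Since $\zeta$ lies in the closed convex hull of $\iota(B)$, any two heavy sides intersect. Since $\zeta-\iota(o)\in\ell^2(\mathcal D)$, for all but finitely many walls the side containing $o$ is heavy. Let $U(B)$ be the set of walls with no heavy side, and let $C(B)$ be the intersection of all heavy sides.

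For $k=1,2$, the set $C(B)$ is clearly nonempty. For $k=3$ we argue in each of the three trees. By Helly's property, the finitely many heavy half-trees that miss $o$ intersect in a nonempty subtree, and this subtree meets every other heavy half-tree. Its nearest point to $o$ therefore lies in all of them.
\end{proof}

\section{Intertwining techniques}\label{s:inter}

In this section $\Om$ is a coupling of arbitrary groups $G$ and $G'$. We use a measured form of Popa's intertwining of subalgebras \cite{Po06b}, close to the partial embeddings of \cite{Sa09}. The lemmas are standard in spirit, and we prove them in the form we need.

A family of maps $f_\alpha$ from $X$ to a countable set $S$ is \emph{tight on $X_0\subset X$} if for every $\e>0$ there is a finite set $F\subset S$ with $\mu\{x\in X_0:f_\alpha(x)\notin F\}<\e$ for all $\alpha$. When $X_0=X$ we simply say \emph{tight}. Tightness is preserved under countable unions of the sets $X_0$, and under composing each $f_\alpha$ with a p.m.p.\ transformation of $X$. For group valued maps it is preserved under inverses and under products of bounded length.

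\begin{defn}
For $P<G$ and $P'\lhd G'$ we write $P\preceq P'$ if the maps $x\mapsto\om(g,x)P'\in G'/P'$, for $g\in P$, form a tight family. Exchanging the two groups defines $P'\preceq P$ for $P'<G'$ and $P\lhd G$.
\end{defn}

This relation does not depend on the choice of $X$ and survives shrinking. If $P\preceq P_1'$ and $P\preceq P_2'$, then $P\preceq P_1'\cap P_2'$. If $P_1\preceq P'$, $P_2\preceq P'$ and $P_1P_2$ is a subgroup, then $P_1P_2\preceq P'$.

\begin{lem}\label{finorb}
Let $P$ act by measure preserving transformations on a space $Y$ that is a countable union of invariant sets of finite measure. Let $y\mapsto A_y$ be an equivariant map from $Y$ to the finite subsets of a countable $P$-set $S$. Then almost every $A_y$ consists of points with finite $P$-orbit.
\end{lem}

\begin{proof}
We may assume that $Y$ has finite measure and that $|A_y|$ is bounded. The measure of $\{y:s\in A_y\}$ is then a summable, $P$-invariant function of $s$.
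\end{proof}

\begin{lem}\label{vectors}
Let $P<G$ and let $S$ be a countable $G'$-set.
\begin{enumerate}
\item Let $X_0\subset X$ be non-null and let $f\colon X_0\to S$. If the maps $x\mapsto\om(g,x)f(x)$, $g\in P$, are tight on $X_0$, then $\rL^2(X\times S)$ has a $P$-invariant vector that does not vanish on $X_0\times S$.
\item If $\rL^2(X\times S)$ has a nonzero $G$-invariant vector, then $S$ has a finite $G'$-orbit.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\xi$ be the indicator of the graph of $f$. For a suitable finite $F\subset S$ we have $\langle\xi,g1_{X\times F}\rangle\geq\mu(X_0)/2$ for all $g\in P$. The vector of minimal norm in the closed convex hull of $P1_{X\times F}$ is invariant and is not orthogonal to $\xi$.

(2) If $\eta$ is such a vector, the finite sets $A_x=\{s:|\eta(x,s)|>\e\}$ are $G$-equivariant, and are not all empty when $\e$ is small. They define a $G'$-equivariant map on the finite measure space $G\backslash\Om$, so Lemma \ref{finorb} applies.
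\end{proof}

\begin{lem}\label{prec}
Let $P<G$, $P'\lhd G'$ and $Q=G'/P'$.
\begin{enumerate}
\item If $P$ is normal and $\rL^2(X\times Q)$ has a nonzero $P$-invariant vector, then $P\preceq P'$ after shrinking.
\item If $P\preceq P'$, there is a $P$-equivariant family $\nu_x\in\Prob(Q)$.
\item If $P_0\lhd G$ and $P'\preceq P_0$, there is a $G$-equivariant Markov operator $\rL^1(X\times Q)\to\ell^1(G/P_0)$. If also $P\preceq P'$, then $P$ has finite image in $G/P_0$.
\end{enumerate}
\end{lem}

\begin{proof}
For a $P$-invariant vector $\eta$, put $X_\eta=\{x:\eta(x,\cdot)\neq0\}$. This set is $P$-invariant.

(1) For $x\in X_\eta$, let $A_x\subset Q$ be the finite set where $|\eta(x,\cdot)|$ is maximal. For $g\in P$ we have $\om(g,x)P'\in A_{g\cdot x}A_x^{-1}$, which gives tightness on $X_\eta$. By normality, all $G$-translates of $\eta$ are $P$-invariant. So tightness holds on the invariant set $G\cdot X_\eta$.

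(2) By Lemma \ref{vectors}(1) with $f=1$, countably many sets $X_\eta$ cover $X$. Make them disjoint, and on each one normalize $|\eta(x,\cdot)|^2$.

(3) Part (2), with the groups exchanged, gives a map $\pi\colon\Om\to\Prob(G/P_0)$ such that $\pi_{gzp'}=g\pi_z$ for $g\in G$ and $p'\in P'$. Identify $X\times Q$ with $\Om/P'$ and send $\xi$ to $\int\xi(z)\pi_z\,dz$. If $P\preceq P'$, then the image of $(x,q)\mapsto\nu_x(q)$ is a nonzero $P$-invariant element of $\ell^1(G/P_0)$.
\end{proof}

\section{Normal subgroups}\label{s:normal}

From now until the end of Section \ref{s:law}, $\Om$ is a coupling of two groups $G=N\rtimes L$ and $G'=N'\rtimes L'$ in the same class $\LR(k)$. For $G'$ we write $\La$, $J$, $K$ in place of $\G$, $I$, $H$, and we put primes on the other objects.

Let $\om_a$ be the composition of $\om$ with $G'\to L'\to\La_a$. We say that $\om$ \emph{splits} if $\om_a$ is tight on $\G_b$ whenever $a\neq b$. In this section we show that the coupling matches the cores and the direct factors.

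\begin{thm}\label{split}
Let $k=1$ or $3$. After shrinking $\Om$ and renumbering the coordinates of $L'$, we have $N\preceq N'$ and $N'\preceq N$, and $\om$ splits.
\end{thm}

The proof uses the following results on bounded cohomology. In all of them, $E$ is a unitary representation on a separable Hilbert space and $E^P$ is its subspace of $P$-invariant vectors.

\begin{itemize}
\item[(B1)] For $P\lhd G$, inflation and restriction form an exact sequence
\[
0\to\Hb(G/P,E^P)\to\Hb(G,E)\to\Hb(P,E);
\]
see \cite[Chapter 12]{Mo01}.
\item[(B2)] $\Hb(P_1\times P_2,E)\simeq\Hb(P_1,E^{P_2})\oplus\Hb(P_2,E^{P_1})$; see \cite[Theorem 14]{BM02} and \cite[Section 3]{MS06}.
\item[(B3)] For a representation $E$ of $G'$, the induction map $\Hb(G',E)\to\Hb(G,\rL^2(X,E))$ is injective \cite[Theorem 4.4]{MS06}.
\item[(B4)] An acylindrically hyperbolic group $Q$ contains $\F_2$ and satisfies $\Hb(Q,\ell^2Q)\neq0$; see \cite{Ha08,HO13,Os16}.
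\item[(B5)] $\Hb(P\wr\Z,E)=0$ for every group $P$ and every $E$ \cite[Theorem 3]{Mo22}.
\end{itemize}

We record two consequences. First, by (B4), (B1) and (B3),
\begin{equation}\label{nonvan}
\Hb(G,\rL^2(X\times Q))\neq0\quad\text{for every acylindrically hyperbolic quotient $Q$ of $G'$}.
\end{equation}
Second, a class in $\Hb(P_1\times P_2,E)$ that vanishes on both factors is zero. Indeed, by (B1) it comes from $\Hb(P_2,E^{P_1})$, and this space injects into $\Hb(P_2,E)$ because $E^{P_1}$ is a direct summand of $E$.

\begin{proof}[Proof of Theorem \ref{split}]
\emph{The case $k=1$.} Choose a free subgroup $\langle u,v\rangle<\G_1$. It acts freely on $I$. Fix a representative in each of its orbits, and let $A\subset I$ consist of the images of these representatives under reduced words beginning with $u^{\pm1}$. The sets $v^nA$, $n\in\Z$, are pairwise disjoint, and so are the sets $u^n(I\setminus A)$. Hence $H^{(A)}$ and $v$ generate a copy of $H^{(A)}\wr\Z$, and similarly for $H^{(I\setminus A)}$ and $u$. By (B5), every class in $\Hb(G,E)$ vanishes on $H^{(A)}$ and on $H^{(I\setminus A)}$, and therefore on their product $N$. Now (B1) gives $\Hb(G,E)\simeq\Hb(\G_1\times\G_2,E^N)$.

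Apply this to $E=\rL^2(X\times\La_a)$. By \eqref{nonvan} and (B2), there is an index $\sigma(a)$ such that $N\rtimes\G_{\sigma(a)}$ has a nonzero invariant vector in $E$. By Lemma \ref{prec}(1) we may shrink $\Om$ so that $\om_a$ is tight on $N\rtimes\G_{\sigma(a)}$. Doing so for $a=1$ and then for $a=2$ gives $N\preceq N'$. By symmetry we can also arrange $N'\preceq N$.

If $\sigma(1)=\sigma(2)$, then $\G_{\sigma(1)}\preceq N'\preceq N$, which contradicts Lemma \ref{prec}(3). So after renumbering $\sigma(1)=2$ and $\sigma(2)=1$, and $\om$ splits.

\smallskip
\emph{The case $k=3$.} We use Lemma \ref{amalgam}. Let $\{a,b,c\}=\{1,2,3\}$, let $c'\in\{1,2,3\}$, and put $E=\rL^2(X\times G'/P'_{c'})$. The subgroup $N_{ab}\times P_c$ is normal in $G$. If neither factor had a nonzero invariant vector in $E$, then (B2) and (B1) would give $\Hb(G,E)=0$, contrary to \eqref{nonvan}. After shrinking finitely many times, we thus have
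\[
N_{ab}\preceq P'_{c'}\quad\text{or}\quad P_c\preceq P'_{c'}\qquad\text{for all }c,c'.
\]
The first relation cannot hold for all three values of $c'$. Otherwise $N_{ab}\preceq1$, and $N_{ab}$ would be finite by Lemma \ref{prec}(3) with $P'$ and $P_0$ trivial. Choose $\sigma(c)$ for which the first relation fails, so that $P_c\preceq P'_{\sigma(c)}$. If $\sigma(a)=\sigma(c)$, then $N_{ab}\subset P_a\preceq P'_{\sigma(c)}$, against the choice of $\sigma(c)$. So $\sigma$ is a permutation, and after renumbering $P_c\preceq P_c'$ for all $c$.

Since $\G_c\subset P_c$, the cocycle splits. Also $N_{ab}=P_a\cap P_b\preceq P_a'\cap P_b'=N'_{ab}$, and so $N\preceq N'$. The relation $N'\preceq N$ follows by symmetry.
\end{proof}

\section{Commuting subgroups}\label{s:comm}

We now locate the acting group $L$, which is not normal. The rigidity comes from its commuting non-amenable factors when $k=1,3$, and from property (T) when $k=2$. This is the same alternative as in \cite{CPS12}, with walls in place of a malleable deformation.

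\begin{thm}\label{subcoupling}
Let $k=1,2$ or $3$. After shrinking $\Om$, there is an $L\times L'$-invariant set $Z\subset\Om$ that is a fundamental domain for both $N$ and $N'$. In particular $Z$ is a coupling of $L$ and $L'$.
\end{thm}

We need three lemmas. Say that a measure preserving action $Q\car W$ has \emph{spectral gap} if there are a finite set $F\subset Q$ and a constant $C$ such that
\begin{equation}\label{gap}
\|\xi\|_1\leq C\sum_{q\in F}\|q\xi-\xi\|_1\qquad\text{for all }\xi\in\rL^1(W),\ \xi\geq0.
\end{equation}
By Reiter's criterion, a free action of a non-amenable group on a countable set has spectral gap. The property pulls back along equivariant Markov operators.

\begin{lem}\label{markov}
Assume that $\om$ splits and that $N'\preceq N$. For $a\neq b$ there is a $\G_a$-equivariant Markov operator $\rL^1(X\times J_{ab})\to\ell^1(L)$. Consequently $\G_a$ has spectral gap on $X\times J_{ab}$ and on $X\times\mathcal E'_{ab}$.

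The assertions about $J_{ab}$ also hold for a coupling of $L$ and $L'$ whose cocycle splits.
\end{lem}

\begin{proof}
For each $c\neq a$, Lemma \ref{prec}(2) provides a $\G_a$-equivariant family $\nu^c_x\in\Prob(\La_c)$. Fix $j_0\in J_{ab}$. Given $x\in X$ and $j\in J_{ab}$, choose the coordinates $\ell'_c$, $c\neq a$, independently with laws $\nu_x^c$. As $\La_a$ acts simply transitively on $J_{ab}$, there is exactly one $\ell'_a$ for which $\ell'j_0=j$. The law of $\ell'$ depends $\G_a$-equivariantly on $(x,j)$, so it defines an equivariant Markov operator $\rL^1(X\times J_{ab})\to\rL^1(X\times L')$. Compose it with the operator $\rL^1(X\times L')\to\ell^1(L)$ of Lemma \ref{prec}(3).

The labelling of walls gives an equivariant Markov operator $\rL^1(X\times\mathcal E'_{ab})\to\rL^1(X\times J_{ab})$. For the last sentence, run the same proof with $N$ and $N'$ trivial.
\end{proof}

Put $D_{ab}(g,x)=|\mathcal S'_{ab}(o,\om(g,x)^{-1}o)|$ and $D=\sum_{a<b}D_{ab}$. The following is Popa's spectral gap principle \cite{Po08} in combinatorial form. No integrability of $D$ is required.

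\begin{lem}\label{spectral}
Let $P,Q<G$ commute. If $Q$ has spectral gap on $X\times\mathcal E'_{ab}$, then the functions $D_{ab}(g,\cdot)$, $g\in P$, form a tight family.
\end{lem}

\begin{proof}
Fix $g\in P$ and put $S_x=\mathcal S'_{ab}(o,\om(g,x)^{-1}o)$. For $q\in Q$ we have $\om(g,q\cdot x)\om(q,x)=\om(q,g\cdot x)\om(g,x)$. Therefore
\[
\om(q,x)^{-1}S_{q\cdot x}=\mathcal S'_{ab}\big(\om(q,x)^{-1}o,\ \om(g,x)^{-1}\om(q,g\cdot x)^{-1}o\big),
\]
and \eqref{quad} gives
\[
|S_x\,\triangle\,\om(q,x)^{-1}S_{q\cdot x}|\leq D(q,x)+D(q,g\cdot x).
\]
For $R>0$ and a finite set $A$, write $\xi_A=1_A/\max(R,|A|)$. Then $\|\xi_A\|_1=\min(1,|A|/R)$ and $\|\xi_A-\xi_B\|_1\leq2\min(1,|A\triangle B|/R)$. Applying \eqref{gap} to the function $x\mapsto\xi_{S_x}$, we obtain
\[
\int_X\min\Big(1,\frac{D_{ab}(g,x)}R\Big)d\mu(x)\leq4C\sum_{q\in F}\int_X\min\Big(1,\frac{D(q,x)}R\Big)d\mu(x).
\]
The right side does not depend on $g$, and it tends to $0$ as $R\to\infty$.
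\end{proof}

\begin{lem}\label{finite}
After shrinking $\Om$, there is an $L$-equivariant family of nonempty finite sets $C_x\subset G'/L'$.
\end{lem}

\begin{proof}
Let $(\xi_n)_{n\in N'}$ be unit vectors spanning a Hilbert space $\mathcal H_t$, with $\langle\xi_n,\xi_{n'}\rangle=e^{-td(n,n')}$. The group $G'$ acts unitarily on $\mathcal H_t$, so $L$ acts on $\rL^2(X,\mathcal H_t)$ through $\om$. The constant function $\xi_o$ has matrix coefficient
\[
\varphi_t(\ell)=\int_Xe^{-tD(\ell,x)}d\mu(x).
\]

We claim that $\varphi_t\to1$ uniformly on $L$ as $t\to0$. The convergence holds pointwise, so for $k=2$ the claim follows from property (T). For $k=1,3$ we shrink and renumber as in Theorem \ref{split}. By Lemma \ref{markov}, both $\G_a$ and $\G_b$ have spectral gap on $X\times\mathcal E'_{ab}$. Every factor of $L$ commutes with one of these two groups, so by Lemma \ref{spectral} the function $D_{ab}$ is tight on every factor. Since $D(gh,x)\leq D(g,h\cdot x)+D(h,x)$, it follows that $D$ is tight on $L$. This proves the claim.

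Given $\e>0$, choose $t$ with $\varphi_t\geq1-\e$. There is then an $L$-invariant $\eta\in\rL^2(X,\mathcal H_t)$ with $\|\eta-\xi_o\|^2\leq2\e$. The sets
\[
B_x=\{n\in N':\|\eta(x)-\xi_n\|<1/2\}
\]
are $L$-equivariant and have diameter at most $(\log2)/t$. They are nonempty outside an $L$-invariant set of measure at most $8\e$. Letting $\e\to0$ and patching along invariant sets, we get an $L$-equivariant family of nonempty bounded sets $B_x$ on all of $X$.

Put $C_x=C(B_x)$, as in Lemma \ref{center}. This set is finite if $|K|=2$. Otherwise $k=1$, and $U(B_x)$ is an $L$-equivariant family of finite subsets of $J$. The normalized indicators of these sets form a $\G_1$-invariant element of $\rL^1(X\times J)$, which vanishes by Lemma \ref{markov}. Hence $U(B_x)=\emptyset$, and again $C_x$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{subcoupling}]
Put $Z_1=\{xg':x\in X,\ g'L'\in C_x\}$. This set is $L\times L'$-invariant and meets each $N'$-orbit in a nonempty finite set. Moreover $Z_1/L'$ is a countable union of $L$-invariant sets of finite measure, according to the value of $|C_x|$. By symmetry, after shrinking again there is an analogous set $Z_2$ that meets each $N$-orbit in a nonempty finite set.

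For $z\in Z_1$, consider the nonempty finite set $A_z=\{n\in N:nz\in Z_2\}$. It satisfies $A_{\ell z\ell'}=\ell A_z\ell^{-1}$. By Lemmas \ref{finorb} and \ref{icc}(2), $A_z=\{1\}$. Thus $Z_1\subset Z_2$, and $nZ_1\cap Z_2=\emptyset$ for $n\neq1$. The symmetric argument gives $Z_2\subset Z_1$, together with the corresponding disjointness for $N'$. So $Z=Z_1=Z_2$ is as required.
\end{proof}

\section{Recovering the group law}\label{s:law}

Let $Z$ be as in Theorem \ref{subcoupling}. We first show that the coupling matches the individual lamps, and then that the resulting bijections between the sets of sites are algebraic.

For $n\in N$ and $z\in Z$ write
\[
nz=(n\cdot z)\,\nu_z(n),\qquad n\cdot z\in Z,\quad\nu_z(n)\in N'.
\]
This defines a measure preserving action of $N$ on $Z$, and $\nu_z(n_1n_2)=\nu_{n_2\cdot z}(n_1)\nu_z(n_2)$. Since $Z$ is a fundamental domain for both $N$ and $N'$, each $\nu_z\colon N\to N'$ is a bijection fixing $1$. For $\ell\in L$ and $\ell'\in L'$,
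\begin{equation}\label{nu}
\nu_{\ell z\ell'}(\ell n\ell^{-1})=\ell'^{-1}\nu_z(n)\ell'.
\end{equation}

\begin{lem}\label{sites}
There are bijections $\phi_z\colon I\to J$, $z\in Z$, such that $\nu_z(H_i)=K_{\phi_z(i)}$ and $\phi_{\ell z\ell'}=\ell'^{-1}\circ\phi_z\circ\ell^{-1}$.
\end{lem}

\begin{proof}
Fix $i\in I$ and nontrivial elements $h\in H$, $h'\in K$. Consider the finite set
\[
A_z=\bigcup_{j\in\supp\nu_z(h_i)}\supp\nu_z^{-1}(h'_j)\ \subset I.
\]
By \eqref{nu}, the map $z\mapsto A_z$ is $L'$-invariant and $L_i$-equivariant. Lemma \ref{finorb} on $Z/L'$ and Lemma \ref{icc}(1) give $A_z=\{i\}$. As $h'$ is arbitrary, $\nu_z^{-1}(K_j)\subset H_i$ whenever $j\in\supp\nu_z(h_i)$.

Symmetrically, $\nu_z(H_i)\subset K_j$ whenever $i\in\supp\nu_z^{-1}(h'_j)$. Together these show that $\nu_z$ maps each $H_i$ onto some $K_j$, and that every $K_j$ arises in this way. The equivariance follows from \eqref{nu}.
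\end{proof}

We regard $L$ and $L'$ as permutation groups of $I$ and $J$. The next theorem is the key step of the paper.

\begin{thm}\label{affine}
For almost every $z\in Z$ we have $\phi_zL\phi_z^{-1}=L'$. Moreover $\G\simeq\La$.
\end{thm}

\begin{proof}
We work with the coupling $Z$ of $L$ and $L'$. The set of $z$ satisfying the conclusion is invariant, so it is enough to prove it after shrinking $Z$: if the complement were non-null, we could apply the same argument to it. Choose $X\subset Z$. Then $\om(L\times X)\subset L'$, and
\begin{equation}\label{phi}
\phi_{\ell\cdot x}(\ell i)=\om(\ell,x)\phi_x(i)\qquad(\ell\in L,\ i\in I).
\end{equation}

\smallskip
\emph{Step 1: we may assume that $\om$ splits.} For $k=1,3$ this is Theorem \ref{split}. Let $k=2$ and $\{a,b,c\}=\{1,2,3\}$. The set $\phi_z(I_{ab})$ depends only on the orbit $Lz$. After shrinking, it almost always meets a fixed orbit $J_{a'b'}$. Its intersection $B$ with $J_{a'b'}=\La$ is a random nonempty subset of $\La$, defined on $L\backslash Z$, whose law is invariant under left translations.

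The subgroup $\Sigma=\langle B^{-1}B\rangle$ is unchanged by left translations of $B$, and $B$ lies in a single coset in $\La/\Sigma$. Conditionally on $\Sigma$, this coset has a $\La$-invariant distribution. So $\Sigma$ has finite index. It is therefore finitely generated and has trivial centralizer. It follows that some finite subset of $B$ has trivial pointwise stabilizer in $\La_{a'}\times\La_{b'}$.

Hence there is a finite set $F\subset I_{ab}$ for which the set $X_0$ of those $x$ such that $\phi_x(F)\subset J_{a'b'}$ and $\phi_x(F)$ has trivial pointwise stabilizer in $\La_{a'}\times\La_{b'}$ is non-null. For $g\in\G_c$, equation \eqref{phi} reads $\phi_{g\cdot x}|_F=\om(g,x)\phi_x|_F$. So $X_0$ is $\G_c$-invariant, and on $X_0$ the coset $\om(g,x)\La_{c'}$ is determined by the two tuples $\phi_x|_F$ and $\phi_{g\cdot x}|_F$. Here $c'$ is the remaining index. These cosets are thus tight on $X_0$, and Lemmas \ref{vectors}(1) and \ref{prec}(1) give $\G_c\preceq\La_{c'}$ after shrinking.

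Repeating this for all indices and in both directions, we obtain maps $\sigma,\tau$ with $\G_c\preceq\La_{\sigma(c)}$ and $\La_{c'}\preceq\G_{\tau(c')}$. By Lemma \ref{prec}(3), $\tau\circ\sigma=\mathrm{id}$. After renumbering, $\G_c\preceq\La_c$ for all $c$, which means that $\om$ splits.

\smallskip
\emph{Step 2: $\phi_x(I_{ab})=J_{ab}$.} This is trivial for $r=2$. For $r=3$ and $i\in I_{ab}$, the graph of $x\mapsto\phi_x(i)$ is a $\G_c$-invariant subset of $X\times J$ of finite measure. By Lemma \ref{markov} it meets $X\times J_{ac}$ and $X\times J_{bc}$ in null sets. So $\phi_x(I_{ab})\subset J_{ab}$, with equality because $\phi_x$ is bijective.

\smallskip
\emph{Step 3: the defect is tight.} Fix $a<b$ and view the restriction of $\phi_x$ to $I_{ab}$ as a bijection $\G\to\La$. For $u,v\in\G$ define
\[
R_{u,v}(x)=\phi_x(1)\,\phi_x(u^{-1})^{-1}\,\phi_x(u^{-1}v)\,\phi_x(v)^{-1}.
\]
Write $(u,v)$ for the corresponding element of $\G_a\times\G_b$, and put
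\[
A_{u,v}=\om_a((u,v),x),\qquad B_{u,v}=\om_b((u,v),x),\qquad\psi_{u,v}=\phi_{(u,v)\cdot x}(1).
\]
By \eqref{phi} we have $\phi_x(u^{-1}v)=A_{u,v}^{-1}\psi_{u,v}B_{u,v}$. Substituting,
\[
R_{u,v}=\psi_{1,1}\,B_{u,1}^{-1}\,\psi_{u,1}^{-1}\,\big(A_{u,1}A_{u,v}^{-1}\big)\,\psi_{u,v}\,\big(B_{u,v}B_{1,v}^{-1}\big)\,\psi_{1,v}^{-1}\,A_{1,v}.
\]
All the maps $\psi_{u,v}$ have the same distribution. The families $B_{u,1}$ and $A_{1,v}$ are tight because $\om$ splits. For the same reason, so are
\[
A_{u,v}A_{u,1}^{-1}=\om_a((1,v),(u,1)\cdot x)\quad\text{and}\quad B_{u,v}B_{1,v}^{-1}=\om_b((u,1),(1,v)\cdot x).
\]
Hence $(R_{u,v})_{u,v\in\G}$ is a tight family.

\smallskip
\emph{Step 4: the defect is trivial.} Let $g\in\G$ and $\delta=(g,g)\in\G_a\times\G_b$. By \eqref{phi},
\[
\phi_{\delta\cdot x}(g\gamma g^{-1})=\om_a(\delta,x)\,\phi_x(\gamma)\,\om_b(\delta,x)^{-1}.
\]
The factors $\om_b$ cancel in the defect, and we get
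\[
\om_a(\delta,x)\,R_{u,v}(x)\,\om_a(\delta,x)^{-1}=R_{gug^{-1},\,gvg^{-1}}(\delta\cdot x).
\]
Fix $u,v$. By Step 3, the left side is tight as $g$ ranges over $\G$. Every $\ell\in L$ can be written as $\ell=\ell_0\delta$, where the $a$-th coordinate of $\ell_0$ is trivial, and $\om_a$ is tight on such elements $\ell_0$. So the whole family
\[
\om_a(\ell,x)\,R_{u,v}(x)\,\om_a(\ell,x)^{-1},\qquad\ell\in L,
\]
is tight. Let $L'$ act on $S=\La\setminus\{1\}$ by conjugation through its $a$-th coordinate. If $\{R_{u,v}\neq1\}$ were non-null, then Lemma \ref{vectors} would produce a finite orbit in $S$. As $\La$ is icc, $R_{u,v}=1$ almost everywhere.

\smallskip
\emph{Step 5: conclusion.} We have shown that $\phi_x(uv)=\phi_x(u)\phi_x(1)^{-1}\phi_x(v)$ on $I_{ab}$. So $\alpha(u)=\phi_x(u)\phi_x(1)^{-1}$ and $\beta(v)=\phi_x(1)^{-1}\phi_x(v)$ define isomorphisms $\G\to\La$, and
\[
\phi_x(u\gamma v^{-1})=\alpha(u)\,\phi_x(\gamma)\,\beta(v)^{-1}.
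\]
Thus $\phi_z|_{I_{ab}}$ conjugates $\G_a$ onto $\La_a$ and $\G_b$ onto $\La_b$, for almost every $z\in Z$. This finishes the proof when $r=2$.

When $r=3$, the orbits $I_{ab}$ and $I_{ac}$ give two isomorphisms $\alpha_z,\alpha'_z\colon\G_a\to\La_a$, and it remains to see that they agree. Both satisfy $\alpha_{\ell z\ell'}=\Ad(\ell'_a)^{-1}\circ\alpha_z\circ\Ad(\ell_a)^{-1}$. So $z\mapsto\alpha_z^{-1}\alpha_z'$ is a map from $Z/L'$ to the countable group $\Aut(\G)$ that is equivariant for conjugation by $\G_a$. It is trivial by Lemmas \ref{finorb} and \ref{icc}(3).
\end{proof}

\begin{lem}\label{invariant}
We have $\phi_{n\cdot z}=\phi_z$ for all $n\in N$.
\end{lem}

\begin{proof}
It suffices to treat $n=h\in H_i\setminus\{1\}$. From $\nu_{h\cdot z}(h^{-1})=\nu_z(h)^{-1}$ we get $\phi_{h\cdot z}(i)=\phi_z(i)$.

Let $i'\neq i$ be a site such that $H_{i'}$ commutes with $H_i$, and let $h'\in H_{i'}\setminus\{1\}$. The element $\nu_z(h'h)=\nu_{h\cdot z}(h')\nu_z(h)$ has as its support the two distinct sites $\phi_{h\cdot z}(i')$ and $\phi_z(i)$. Computing it as $\nu_z(hh')$ shows that this support contains $\phi_z(i')$. Hence $\phi_{h\cdot z}(i')=\phi_z(i')$. This proves the lemma for $k=1,2$.

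For $k=3$, we have shown that $\sigma=\phi_z^{-1}\phi_{h\cdot z}$ fixes $i$ and every point of the two orbits not containing $i$. By Theorem \ref{affine}, $\sigma$ normalizes $L$. Since $L$ acts faithfully on the union of those two orbits, $\sigma$ centralizes $L$. So $\sigma$ also fixes every point of $Li$.
\end{proof}

\section{OE-superrigidity results}\label{s:OE}

The preceding sections show that couplings within a class are algebraic, in the following sense. We write $\bar g\in L$ for the image of $g\in G$, and similarly in $G'$.

\begin{thm}\label{taut}
Let $\Om$ be any coupling of $G,G'\in\LR(k)$.
\begin{enumerate}
\item There is a map $\Phi\colon\Om\to\Iso(L',L)$ such that $\Phi(gzg')=\Ad(\bar g)\circ\Phi(z)\circ\Ad(\bar g')$.
\item If $|H|=|K|=2$, there is a map $\Phi\colon\Om\to\Iso(G',G)$ such that $\Phi(gzg')=\Ad(g)\circ\Phi(z)\circ\Ad(g')$.
\end{enumerate}
\end{thm}

\begin{proof}
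By exhaustion, it suffices to construct $\Phi$ after shrinking. So we may use $Z$ and $\phi_z$ from Section \ref{s:law}.

(2) By Theorem \ref{affine}, $\phi_z$ conjugates $L$ onto $L'$, and in particular it maps orbits onto orbits. Hence there is an isomorphism $\theta_z\colon G\to G'$ with
\[
\theta_z(\ell)=\phi_z\ell\phi_z^{-1},\qquad\theta_z(s_i)=s'_{\phi_z(i)}.
\]
It satisfies $\theta_{\ell z\ell'}=\Ad(\ell')^{-1}\circ\theta_z\circ\Ad(\ell)^{-1}$, and $\theta_{n\cdot z}=\theta_z$ by Lemma \ref{invariant}. Since $\nu_z(s_i)=\theta_z(s_i)$, the cocycle identity gives $\nu_z(n)=\theta_z(n)$ for all $n\in N$. Define
\[
\Phi(zn')=\theta_z^{-1}\circ\Ad(n')\qquad(z\in Z,\ n'\in N').
\]
This map is equivariant under $G'$ and under $L$. For $n\in N$ and $z\in Z$,
\[
\Phi(nz)=\Phi\big((n\cdot z)\theta_z(n)\big)=\theta_z^{-1}\circ\Ad(\theta_z(n))=\Ad(n)\circ\Phi(z).
\]

(1) Let $\Phi(zn')$ be the isomorphism $\ell'\mapsto\phi_z^{-1}\ell'\phi_z$. Equivariance follows from Lemmas \ref{sites} and \ref{invariant}.
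\end{proof}

To pass from self-couplings to couplings with an unknown group we use Furman's argument \cite{Fu99a}; see also \cite{MS06,Ki11}. We include the short proof.

\begin{lem}\label{furman}
Let $\pi\colon G\to\mathbf G$ be a homomorphism to a countable group in which every nontrivial element has infinitely many $\pi(G)$-conjugates. Assume that every self-coupling of $G$ admits a map $\Phi$ to $\mathbf G$ with $\Phi(gzg')=\pi(g)\Phi(z)\pi(g')$.

Let $\Om$ be a coupling of $G$ with a group $\Theta$. Then there are a homomorphism $\rho\colon\Theta\to\mathbf G$ and a map $\Psi\colon\Om\to\mathbf G$ such that $\Psi(gz\theta)=\pi(g)\Psi(z)\rho(\theta)$ and $\Om_0=\Psi^{-1}(1)$ is non-null. Moreover $\Om_0$ is a coupling of $\ker\pi$ and $\ker\rho$, and $\pi(G)\cap\rho(\Theta)$ has finite index in both $\pi(G)$ and $\rho(\Theta)$.
\end{lem}

\begin{proof}
The quotient $(\Om\times\Om)/\Theta$ by the diagonal action is a self-coupling of $G$. So there is a $\Theta$-invariant map $\Phi\colon\Om\times\Om\to\mathbf G$ with $\Phi(gz,g'w)=\pi(g)\Phi(z,w)\pi(g')^{-1}$. The map
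\[
(z,w,y)\mapsto\Phi(z,w)\,\Phi(w,y)\,\Phi(z,y)^{-1}
\]
descends to the finite measure space $(\Om\times G\backslash\Om\times G\backslash\Om)/\Theta$, where it is equivariant for conjugation by $\pi(G)$. It is trivial by Lemma \ref{finorb}.

Fix a generic $y$ and put $\Psi(z)=\Phi(z,y)$. Then $\Psi(gz)=\pi(g)\Psi(z)$ and $\Phi(z,w)=\Psi(z)\Psi(w)^{-1}$. Since $\Phi$ is $\Theta$-invariant, $\rho(\theta)=\Psi(z)^{-1}\Psi(z\theta)$ does not depend on $z$, and $\rho$ is a homomorphism. After multiplying $\Psi$ on the right by a constant and conjugating $\rho$ accordingly, $\Om_0$ is non-null.

The set $\Om_0$ is invariant under $\ker\pi\times\ker\rho$, and $\Om_0/\ker\rho$ embeds in the finite measure space $\Om/\Theta$. Its translates by elements $g\in G$ with distinct cosets $\pi(g)\rho(\Theta)$ are disjoint, so there are only finitely many such cosets. The same reasoning applies in $G\backslash\Om$.
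\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The group $G$ is finitely generated and icc. So $\mathbf G=\Aut(G)$ is countable, and $\pi=\Ad$ identifies $G$ with a subgroup of $\mathbf G$. By Lemma \ref{icc}(3) and Theorem \ref{taut}(2), Lemma \ref{furman} applies to any coupling $\Om$ of $G$ with a group $\Theta$. The group $\ker\rho$ is ME to the trivial group, hence finite. The group $G_0=G\cap\rho(\Theta)$ has finite index in $G$, and $\Theta_0=\rho^{-1}(G_0)$ has finite index in $\Theta$. Thus $G$ and $\Theta$ are virtually isomorphic.

Now let $G\car X$ and $\Theta\car Y$ be stably OE. By \cite[Theorem 3.3]{Fu99b} there is an ergodic coupling $\Om$ with $\Om/\Theta\simeq X$ as $G$-spaces and $G\backslash\Om\simeq Y$ as $\Theta$-spaces. If the actions are OE, it can be chosen so that these two quotients have the same measure.

By ergodicity $\Om=G\,\Om_0\,\Theta$. Let $\Theta_0$ act on $\Om_0$ by $z\mapsto\rho(\theta)z\theta^{-1}$. The equivariance of $\Psi$ shows that $\Theta\car Y$ is induced from $\Theta_0\car\Om_0$, and that $G\car X$ is induced from the quotient action $G_0\car\Om_0/\ker\rho$. So the two actions are virtually conjugate.

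If $G\car X$ is aperiodic, then $G_0=G$. The two quotients then have measures $m(\Om_0)/|\ker\rho|$ and $[\Theta:\Theta_0]\,m(\Om_0)$. When these are equal, $\ker\rho=1$ and $\Theta_0=\Theta$, so the actions are conjugate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(1) Suppose that the two wreath products are ME. Then $\G\simeq\La$ by Theorem \ref{affine}. Fix $i\in I$. The action of $H=H_i$ on $Z$ commutes with $L'$, so it descends to $Z/L'$. Let $c(h,z)\in K$ be the $\phi_z(i)$-th coordinate of $\nu_z(h_i)$. By \eqref{nu} and Lemma \ref{invariant}, $c$ is a cocycle $H\times Z/L'\to K$. By Lemma \ref{sites}, $h\mapsto c(h,z)$ is a bijection.

After taking the product with a free p.m.p.\ action of $H$, we may assume that $H$ acts freely. The rule $c(h,z)*z=h\cdot z$ then defines a free p.m.p.\ action of $K$ with the same orbits. Passing to an ergodic component shows that $H$ and $K$ are orbit equivalent.

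The converse is well known, see \cite{DKLT22}. Let $\G=\La$, let $H$ and $K$ act freely on $X_0$ with the same orbits, and let $L\car Y_0$ be a free p.m.p.\ action. Then the two wreath products act freely on $X_0^I\times Y_0$ with the same orbits.

(2) Apply Lemma \ref{furman} with $\mathbf G=\Aut(L)$ and $\pi(g)=\Ad(\bar g)$, using Theorem \ref{taut}(1). Here $\ker\pi=H^{(\G)}$ and $\pi(G)\simeq\G\times\G$, so we can take $\Theta_1=\ker\rho$.
\end{proof}

\begin{rem}\label{examples}
(i) The class $\LR(2)$ contains torsion groups. A non-elementary hyperbolic group with property (T) has an infinite torsion quotient \cite{Ol93}, and any just infinite quotient of the latter is icc.

(ii) Theorem \ref{A} fails for lamp groups of order $4$. The groups $(\Z/4\Z)\wr_{\F_2}(\F_2\times\F_2)$ and $(\Z/2\Z)^2\wr_{\F_2}(\F_2\times\F_2)$ are ME by Theorem \ref{B}. They are not commensurable, since only the first has elements of order $4$ in every finite index subgroup. Being icc, they are not virtually isomorphic.

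(iii) By \cite{OW80}, $(\Z/2\Z)\wr_\G(\G\times\G)$ is not superrigid when $\G$ is infinite amenable. We do not know whether it is superrigid for every finitely generated non-amenable icc group $\G$.
\end{rem}

\section{W$^*$-superrigidity results}\label{s:W}

To deduce Theorem \ref{C}, we show that the crossed products by $T(\G)$ have only one Cartan subalgebra. We write $\prec_M$ for Popa's intertwining relation \cite{Po06b}. The main input is the following result of Ioana.

\begin{thm}[{\cite[Theorem 7.1]{Io15}}]\label{ioana}
Let $Q=Q_1*_\Sigma Q_2$ with $[Q_1:\Sigma]\geq2$ and $[Q_2:\Sigma]\geq3$, and assume that some finitely many conjugates of $\Sigma$ have finite intersection. Let $Q\car(D,\tau)$ be a trace preserving action such that $M=D\rtimes Q$ is a factor. Then every regular amenable subalgebra $B\subset M$ satisfies $B\prec_MD$.
\end{thm}

\begin{prop}\label{cartan}
Let $G\in\LR(3)$ and let $G\car X$ be a free ergodic p.m.p.\ action. Then every Cartan subalgebra $B$ of $M=\rL^\infty(X)\rtimes G$ is unitarily conjugate to $A=\rL^\infty(X)$.
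\end{prop}

\begin{proof}
By Lemma \ref{amalgam}, $M=(A\rtimes P_c)\rtimes G_c$ and $G_c$ satisfies the hypotheses of Theorem \ref{ioana}. Hence $B\prec_MA\rtimes P_c$ for $c=1,2,3$.

For $F\subset G$, let $p_F$ be the orthogonal projection of $\rL^2(M)$ onto the closed span of the spaces $Au_g$, $g\in F$. Since $B$ is regular in the factor $M$ and $P_c$ is normal in $G$, \cite[Lemma 2.5 and Proposition 2.6]{Va13} provide finite sets $F_c\subset G$ such that
\[
\|b-p_{F_cP_c}(b)\|_2\leq1/4\qquad\text{for all }b\in B\text{ with }\|b\|\leq1.
\]
The set $F=F_1P_1\cap F_2P_2\cap F_3P_3$ is finite, because $P_1\cap P_2\cap P_3=1$. Every unitary $b\in B$ satisfies $\|p_F(b)\|_2\geq1/4$. Therefore $B\prec_MA$, and two Cartan subalgebras related in this way are unitarily conjugate \cite[Theorem A.1]{Po06a}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The isomorphism carries the amplified Cartan subalgebra $\rL^\infty(Y)^t$ onto a Cartan subalgebra of $\rL^\infty(X)\rtimes T(\G)$. By Proposition \ref{cartan}, we may assume that its image is $\rL^\infty(X)$. The two actions are then stably OE, and OE if $t=1$. Theorem \ref{A} finishes the proof.
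\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Given a finitely generated group $Q$, the group $\G=Q*\F_2$ is finitely generated, non-amenable and icc. There are retractions $T(\G)\to\G^3\to\G\to Q$. By \eqref{pres}, $T(\G)$ is finitely generated, and it is finitely presented when $Q$ is.
\end{proof}

\begin{rem}\label{twocartan}
Proposition \ref{cartan} fails for $G=(\Z/2\Z)\wr_\G(\G\times\G)$, by a duality argument of the kind used in \cite[Section 7]{OP10}. For the natural action on $X=(\Z/2\Z)^\G$, the crossed product is $M=M_2(\mathbb C)^{\otimes\G}\rtimes(\G\times\G)$. Conjugating each tensor factor by the Hadamard matrix defines an automorphism of $M$ that carries $\rL^\infty(X)$ onto the group algebra $\rL(N)$. So $\rL(N)$ is a Cartan subalgebra, while $\rL(N)\nprec_M\rL^\infty(X)$ because $N$ is infinite. This is the reason for taking the lamps in each orbit to be free in the class $\LR(3)$.
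\end{rem}

\end{document}
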